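\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{Regularity of stable minimal hypersurfaces at the edge of a thin obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
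We study stable minimal hypersurfaces of $\R^{n+1}$ that avoid a thin obstacle but may rest on its edge, with any number of sheets. We prove that, in every dimension, they are regular up to the edge. Locally they are finite unions of smooth hypersurfaces with boundary and of at most one graph with a free boundary, which is $C^{1,\alpha}$ on each side. No minimizing property is assumed.

We prove two related results in wider settings. Stable hypersurfaces with a smooth oriented boundary have unique boundary tangent cones, of multiplicity one, and hence no boundary branch points. Moreover, a monotonicity formula for the angle around the edge gives uniqueness of tangent cones for arbitrary stationary varifolds, of any multiplicity, at the edge of a thin obstacle and, in any codimension, at convex boundaries.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Minimal surfaces along a wire}

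Let $\Gamma\subset\R^{n+1}$, $n\ge2$, be a smooth submanifold of dimension $n-1$, which we think of as a wire. We ask how a hypersurface that is minimal away from $\Gamma$ can behave near $\Gamma$. Three classical theories bear on this question.

\begin{itemize}
\item The Plateau problem, where $\Gamma$ is the boundary of the surface. Allard \cite{All75} proved that a stationary integral varifold is regular at boundary points of density $1/2$. Hardt and Simon \cite{HS79} proved that area minimizing oriented hypersurfaces are regular at all boundary points, in every dimension.

\item The thin obstacle problem of De Giorgi \cite{DG73}, where $\Gamma$ is the edge of a hypersurface $\OO$ that the surface cannot cross. Fern\'andez-Real and Serra \cite{FRS} proved that perimeter minimizers are $C^{1,1/2-}$ up to $\Gamma$, again in every dimension. For graphs see \cite{FoS,Sta26}.

\item The interior theory of stable minimal hypersurfaces, due to Schoen and Simon \cite{SS81} and Wickramasekera \cite{Wic14}. This is the class to which min-max constructions lead. It allows any number of sheets, and it has the same interior regularity as the class of minimizers.
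\end{itemize}

In \cite{HS79} and \cite{FRS}, comparison with competitors controls how the sheets are arranged at the wire. For a stable hypersurface no such comparison is available. Many sheets may arrive at $\Gamma$, they may be tangent to each other, and they may be joined by necks that accumulate on $\Gamma$. The boundary results that we know in this class, due to De Lellis and Ramic \cite{DLR}, require a convex barrier and a single boundary sheet.

In this paper we extend the theory of stable hypersurfaces up to the edge of a thin obstacle, with no restriction on the number of sheets.

\begin{defi}\label{def.stable}
Let $B$ be an open ball in which $\Gamma$ is properly embedded. A \emph{stable minimal hypersurface in $B\setminus\Gamma$} is a smooth, embedded, two-sided hypersurface $M\subset B\setminus\Gamma$ of finite area such that:
\begin{enumerate}[(i)]
\item the varifold $|M|$ is stationary in $B\setminus\Gamma$;
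\item the set $\sing M:=(B\cap\overline M)\setminus(M\cup\Gamma)$ has $\HH^{n-2}(\sing M)=0$;
\item $\int_M|A|^2\varphi^2\le\int_M|\nabla\varphi|^2$ for all $\varphi\in C^1_c(M)$.
\end{enumerate}
As usual, $M$ is taken to contain all the regular points of $\overline M$ in $B\setminus \Gamma$.
\end{defi}

Nothing is assumed along $\Gamma$. There is no boundary condition, and the wire may push or pull the surface. We use Fermi coordinates $(x,y)\in\R^2\times\R^{n-1}$, in which $\Gamma=\{x=0\}$. Our main result is the following.

\begin{thm}\label{thm.main}
Let $\OO\subset B$ be a smooth hypersurface with boundary $\Gamma$, and let $M$ be a stable minimal hypersurface in $B\setminus\Gamma$ with $\overline M\cap\OO\subset\Gamma$. Then every $p\in\overline M\cap\Gamma$ has a neighborhood in which $\sing M$ is empty and $\overline M$ is the union of finitely many pieces, disjoint outside $\Gamma$, of the following two kinds:
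\begin{enumerate}[(a)]
\item smooth hypersurfaces with boundary $\Gamma$;
\item at most one graph $\{x_2=u(x_1,y)\}$, in suitable Fermi coordinates centered at $p$. The function $u$ is continuous, is $C^{1,\alpha}$ up to $\{x_1=0\}$ from each side, and satisfies $u(0)=|\nabla u(0)|=0$ and $u\ge0$ on $\{x_1=0\}$. It is smooth outside the contact set $\{x_1=0,\ u=0\}$.
\end{enumerate}
Here $\alpha>0$ depends only on $n$. The tangent half-hyperplanes of the pieces at $p$ are all distinct.
\end{thm}

\begin{rem}\label{rem.main}
We add some comments on the statement.
\begin{enumerate}
\item Any number of pieces can occur: take half-hyperplanes with a common boundary. When the wire only pushes, the piece (b) solves the nonparametric thin obstacle problem.

\item The theorem holds also for $n\ge7$, where $M$ may have singular points away from $\Gamma$. Without the obstacle it is false, as one sees by passing a wire through the vertex of the Simons cone.

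\item The size of the neighborhood cannot be bounded in terms of the area. Half of Enneper's surface \cite{Whi96}, given by $(y+ix_1,x_2)=(z^3/3+\bar z,\operatorname{Im}z^2)$ for $\operatorname{Im}z>0$, is stable and avoids $\{x_2=0,\ x_1>0\}$. Its blow-downs have three sheets, two of which coincide.

\item We do not obtain the sharp value of $\alpha$, and we do not treat surfaces that stick to the faces of a curved obstacle. For minimizers, \cite{FRS} allows sticking and gives every $\alpha<1/2$.
\end{enumerate}
\end{rem}

\subsection{Blow-ups}

Write $r=|x|$ and $\omega=x/r$, and in codimension one $\omega=(\cos\theta,\sin\theta)$. We call the half-plane $H_\omega=\{(t\omega,y):t>0\}$ a \emph{page}. A \emph{book} is a finite sum of pages with positive integer multiplicities.

For stationary varifolds, uniqueness of tangent cones of higher multiplicity is a well-known open problem in the interior. At the edge of a thin obstacle it turns out to hold in complete generality. In the next statement the codimension $k$ is arbitrary, so that $x\in\R^{k+1}$ and $\omega\in S^k$.

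\begin{thm}\label{thm.unique}
Let $\Gamma\subset\R^{n+k}$ be a smooth $(n-1)$-dimensional submanifold, and let $V$ be a stationary $n$-varifold of finite mass in $B\setminus\Gamma$. Assume that, near $p\in\Gamma\cap B$, one of the following holds on $\spt\|V\|\setminus\Gamma$:
\begin{enumerate}[(i)]
\item $k=1$ and $\theta$ has a bounded continuous branch;
\item $\omega\cdot e\ge c$ for some unit vector $e$ and some $c>0$.
\end{enumerate}
Then $V$ has a unique tangent varifold at $p$. It has the form $\int|H_\omega|\,d\sigma(\omega)$ for a finite measure $\sigma$ on $S^k$, and it is a book if $V$ is integral.
\end{thm}

Condition (i) holds when $V$ avoids a thin obstacle with edge $\Gamma$. Condition (ii) is the usual wedge condition. It holds when $\Gamma$ lies on the boundary of a uniformly convex domain and $V$ lies in the convex hull of $\Gamma$. Under that condition, uniqueness at arbitrary multiplicity was proved for area minimizing currents by Fleschler \cite{Fle24}, with a power rate; see \cite{DLNS} for $n=2$. Theorem~\ref{thm.unique} gives no rate, but it uses only stationarity.

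\subsection{Consequences for the Plateau problem}

We say that $M$ is \emph{unlinked} near $p$ if $\theta$ has a continuous branch on $M$ near $p$, bounded or not. The first step towards Theorem~\ref{thm.main} needs only this property.

\begin{thm}\label{thm.simple}
Let $M$ be a stable minimal hypersurface in $B\setminus\Gamma$, unlinked near $p\in\overline M\cap\Gamma$. Then $M$ has a unique tangent cone at $p$, and approaches it at a power rate. This cone is a book in which every page has multiplicity one.
\end{thm}

\begin{cor}\label{cor.plateau}
Let $M$ be an oriented stable minimal hypersurface in $B\setminus\Gamma$ whose boundary in $B$, as a current, is $\Gamma$. Then the conclusion of Theorem~\ref{thm.simple} holds at every $p\in\Gamma\cap B$. If the tangent cone at $p$ lies in a hyperplane, or is an area minimizing current, then $\overline M$ is a smooth hypersurface with boundary near $p$.
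\end{cor}

Thus stable embedded hypersurfaces have no boundary branch points. For minimizers this is the central step of \cite{HS79}. For least-area disks in $\R^3$, which need not be embedded, it was proved recently by Gao \cite{Gao26}. In the setting of Corollary~\ref{cor.plateau}, we do not prove regularity at points where the book has three or more pages and no obstacle fits.

\subsection{On the proofs}

Testing stationarity with the rotation field around $\Gamma$, multiplied by a function of $\theta$, shows that boundary cones are books. This idea goes back to \cite{All75,HS79}. We use it quantitatively, on each level set of $\theta$ separately. It then bounds the oscillation of $\theta$ on every sheet \emph{linearly} by the error in the monotonicity formula, however close the sheets are to each other. Together with an identity of Simon \cite{Sim93}, this gives a power decay at every multiplicity. Hopf's lemma then separates the pages, as in \cite{HS79}. The same field, with a convex function of $\theta$, gives Theorem~\ref{thm.unique}.

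It remains to exclude small necks near the wire. The Schoen--Simon inequality does not see them, because test functions must vanish on $\Gamma$. The natural test function is the component $\nu_y$ of the normal along $\Gamma$, truncated as in Bellettini's approach \cite{Bel25} to the interior theory. Here, however, there is no pointwise gain, and equality is attained by half of Enneper's surface. We show that equality forces the surface to be a graph in a direction parallel to $\Gamma$, and that a flux argument in the spirit of Jenkins and Serrin \cite{JS66} excludes such graphs once they omit a sector. By compactness, each neck then contributes a definite gain, and a Liouville theorem follows. Finally we split the surface into pieces, using a paraboloid barrier and a dichotomy adapted from \cite{FRS}.

\subsection{Organization of the paper}

Section~\ref{sec.prelim} fixes notation and collects known results. Theorem~\ref{thm.simple} and Corollary~\ref{cor.plateau} are proved in Section~\ref{sec.decay}. Section~\ref{sec.entire} contains the Liouville theorem and Section~\ref{sec.barrier} the barrier arguments. Theorem~\ref{thm.main} is proved in Section~\ref{sec.reg}. Section~\ref{sec.mono}, which depends only on Section~\ref{sec.prelim}, contains the proof of Theorem~\ref{thm.unique}.

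\section{Notation and preliminary results}\label{sec.prelim}

\subsection{Conventions and notation}

We work in Fermi coordinates $X=(x,y)$ centered at $p$, and $k=1$ except in Section~\ref{sec.mono}. The wire becomes $L=\{x=0\}$, and the Euclidean metric becomes a smooth metric $g$, equal to $dx^2+g_\Gamma$ along $L$. When we move the origin to another point of $L$, we make a linear change of $y$ so that again $g(0)=\mathrm{id}$. This does not affect $r$ or $\omega$. After a dilation, everything is defined in $B_4$, the area is at most $Q$, and
\[
\Lambda:=\sum_{j=1}^4\|D^jg\|_{L^\infty(B_4)}
\]
is small. Rescaling by a factor $1/\rho\ge1$ replaces $\Lambda$ by at most $\Lambda\rho$. Constants depend on $n$, $k$ and $Q$ unless otherwise indicated.

Lengths, measures, normals and the second fundamental form $A$ refer to the Euclidean structure of the coordinates. The Laplacian $\Delta_M$, and the gradients that appear with it, refer to $g$. Thus $\Delta_MX=O(\Lambda)$ on a minimal hypersurface.

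Given an $n$-plane $T$ at $X\notin L$, let $P_T$ be the projection onto $T$ and $v^\perp=v-P_Tv$. Let $\Pi$ be the projection onto the normal space of the page through $X$, and set
\[
a^2:=\tr(P_T\Pi)=\sum_{i=1}^n|e_i^\perp|^2,
\]
where $e_1,\dots,e_n$ is an orthonormal basis of that page. In particular
\begin{equation}\label{eq.a}
|x^\perp|\le a\,r,\qquad |X^\perp|\le a\,|X|.
\end{equation}
For $k=1$ we write $\nu=(\nu_x,\nu_y)$ for the unit normal and $J=(-x_2,x_1,0)$ for the rotation field. Then $a=|P_TJ|/r$. We also set
\[
b:=|\nu_y|\le a,\qquad \EE(\rho):=\rho^{-n}\int_{M\cap B_\rho}b^2.
\]
A \emph{slice} of $M$ is a set $M\cap\{y=\text{const}\}$. A \emph{sheet} is a portion of $M$ of the form $\{\theta=\vartheta(r,y)\}$.

\subsection{Preliminary results}

Let $V$ be a $g$-stationary varifold of finite mass in $B_4\setminus L$. By \cite[Section 3]{All75}, $V$ is also stationary with respect to $C^1$ fields that are tangent to $L$ along $L$, and $\|V\|(B_\rho(z))\le C\rho^n$ for $z\in L\cap B_3$ and $\rho\le1$. Lipschitz fields that vanish on $L$ and are $C^1$ elsewhere are admissible too, by a cut-off. For all these fields, with compact support in $B_4$,
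\begin{equation}\label{eq.fv}
\Big|\int\dv_TY\,dV\Big|\le C\Lambda\int\big(|Y|+|X||DY|\big)\,d\|V\|.
\end{equation}
The area bound also shows that limits of such varifolds give no mass to $L$.

Let $\phi(t)=(1-t^2)_+^4$ and $\zeta(t)=-\phi'(t)/t=8(1-t^2)_+^3$. Write $\phi_\rho=\phi(|X|/\rho)$ and $\zeta_\rho=\zeta(|X|/\rho)$. Define $\Theta(\rho)=c_n\rho^{-n}\int\phi_\rho\,d\|V\|$, normalized so that a page has $\Theta=1/2$. Taking $Y=\phi_\rho X$ in \eqref{eq.fv} gives the usual monotonicity formula
\[
\rho\,\Theta'(\rho)=c_n\rho^{-n-2}\int\zeta_\rho|X^\perp|^2\,dV+O(\Lambda\rho).
\]
Hence the density $\Theta(0)$ exists and is upper semicontinuous along $L$. For integral $V$ it is positive at points of the support. For $C_0$ large, the function $m(\rho):=\Theta(\rho)-\Theta(0)+C_0\Lambda\rho$ is nonnegative and nondecreasing, and
\begin{equation}\label{eq.delta}
\delta(\rho)^2:=\rho^{-n-2}\int_{B_\rho}|X^\perp|^2\,dV+\Lambda\rho\ \le\ C\big(m(2\rho)-m(\rho)\big)\qquad\text{for }\rho\le1.
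\end{equation}

\begin{rem}\label{rem.book}
Suppose that $\Lambda=0$ and $a=0$ $V$-almost everywhere in a ball centered on $L$. Testing with $\varphi\,\partial_r$ and $\varphi\,\partial_{y_i}$ shows that $\partial_r\varphi$ and $\partial_{y_i}\varphi$ have zero integral for every $\varphi$ supported away from $L$. Therefore $V=\int|H_\omega|\,d\sigma(\omega)$ in that ball.
\end{rem}

We will use the following two theorems.

\smallskip
\emph{Compactness} \cite{SS81}. Let $M_i$ be stable minimal hypersurfaces in an open set, for metrics converging in $C^3$, with bounded areas. Then a subsequence converges, as varifolds, to an integer combination of the components of a locally stable minimal hypersurface, whose singular set has dimension at most $n-7$. Away from this set the convergence is smooth, with multiplicity. A point at which a tangent cone is a multiple of a hyperplane is regular.

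\smallskip
\emph{Boundary regularity} \cite{All75}. An integral varifold that is stationary away from $\Gamma$, and has density $1/2$ at $p\in\Gamma$, is near $p$ a smooth submanifold with boundary $\Gamma$.

\smallskip
Since $\HH^{n-2}(\sing M)=0$, the singular set has zero capacity. In integrations by parts, bounded functions need not vanish near it, and we will not repeat this.

\begin{lem}\label{lem.int}
There are $\eps_0>0$ and $C$ with the following property. Let $M$ be a stable minimal hypersurface in a whole ball $B_\rho(P)$, with area at most $Q\rho^n$, and let
\[
\eps^2:=\rho^{-n}\int_{M\cap B_\rho(P)}b^2+\Lambda^2\rho^2 .
\]
If $\eps\le\eps_0$, then $M$ has no singular points in $B_{\rho/2}(P)$, and $b+\rho|A|\le C\eps$ there. In any case,
\[
\rho^{2-n}\int_{M\cap B_{\rho/2}(P)}|A|^2\le C\min\{1,\eps^2\}.
\]
\end{lem}

\begin{proof}
Take $\rho=1$. Any limit of hypersurfaces with $\eps\to0$ is locally invariant under translations along $L$. So is its singular set, which is therefore empty. Thus the limit is a union of disjoint hyperplanes parallel to $L$, and the convergence is smooth. Hence, for $\eps_0$ small, $M$ consists near $B_{1/2}(P)$ of graphs $w(s,y)$ with small $C^3$ norm over such hyperplanes.

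The derivatives $\partial_{y_i}w$ solve linear elliptic equations with right-hand side $O(\Lambda)$. So $|\nabla_yw|+|\nabla\nabla_yw|\le C\eps$, and the equation for $w$ then bounds $\partial_{ss}w$. This proves the first assertion. For $\eps>\eps_0$, the last one follows from the stability inequality.
\end{proof}

\begin{lem}\label{lem.hardy}
Let $M$ be a stable minimal hypersurface in $B_4\setminus L$. If $v$ is bounded and locally Lipschitz on $M$, and vanishes near $\partial B_4$, then
\[
\int_Mv^2\le C\int_Mr^2|\nabla v|^2 .
\]
\end{lem}

\begin{proof}
We have $\Delta_Mr^2=2|\nabla x|^2+O(\Lambda)\ge1$. For $v$ with compact support in $M$, multiply by $v^2$ and integrate by parts. In general, cut off at $r\sim s$. The error is bounded by the area of $M\cap\{r<2s\}$, which tends to zero with $s$.
\end{proof}

\section{Improvement of closeness to a book}\label{sec.decay}

Throughout this section $M$ is a stable, unlinked minimal hypersurface in $B_4\setminus L$, and $\delta=\delta(1)$. We start with the estimate on which the section rests.

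\begin{lem}\label{lem.flux}
For every $\psi\in C^1(\R)$ with $\psi$ and $\psi'$ bounded,
\[
\Big|\int_M\phi_1\,\psi'(\theta)\,a^2\Big|\le C\delta\,\|\psi\|_\infty+C\Lambda\|\psi'\|_\infty .
\]
\end{lem}

\begin{proof}
The field $J$ is a Killing field with $J\cdot X=0$. Hence
\[
\dv_M\big(\phi_1\psi(\theta)J\big)=\phi_1\psi'(\theta)a^2+\zeta_1\psi(\theta)\,J\cdot X^\perp .
\]
Although $\psi(\theta)J$ is defined only along $M$, it is locally the restriction of an ambient field. So \eqref{eq.fv} applies, after cutting off near $L\cup\sing M$, and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{lem.books}
If $\delta\to0$ along a sequence $M_i$, then a subsequence converges in $B_1$ to a book (possibly zero), smoothly away from $L$.
\end{lem}

\begin{proof}
Pass to a limit by the compactness theorem. Near a regular point of the limit, some portion of $M_i$ converges smoothly. Let $t_i$ be a value of $\theta$ on that portion. Lemma~\ref{lem.flux} with $\psi=\arctan(\,\cdot\,-t_i)$ shows that $a=0$ near the point. By Remark~\ref{rem.book} and integrality, the limit is a book. In particular it has no singular points outside $L$.
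\end{proof}

It follows that all tangent cones are books, so that $2\Theta(0)$ is an integer. The next lemma is uniform with respect to the distances between the sheets.

\begin{lem}\label{lem.sheets}
Given $\eta\in(0,1/16)$, there are $\delta_\eta>0$ and $C_\eta$ such that, if $\delta\le\delta_\eta$, then $M\cap B_{7/8}\cap\{r\ge\eta\}$ consists of $q$ sheets $\theta=\vartheta_j(r,y)$ with
\[
|\nabla\vartheta_j|\le C_\eta\,\delta .
\]
Here $q$ is the integer closest to $2\Theta(1)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem.books}, the sheets exist over the larger convex set $\Omega=\{r>\eta/2,\ r^2+|y|^2<(15/16)^2\}$, and their gradients are small in $C^2$. Let $\vartheta$ be one of them and let $c$ be its median. On this sheet, $a^2$ is comparable to $|\nabla\vartheta|^2$.

For $t\ge\delta$, choose $\psi$ with $|\psi|\le2$, $0\le\psi'\le1/t$, and $\psi'=1/t$ on $[c-t,c+t]$. Since $\Lambda\le\delta^2$, Lemma~\ref{lem.flux} gives
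\[
\int_{\Omega\cap\{|\vartheta-c|<t\}}|\nabla\vartheta|^2\le C_\eta\,t\,\delta .
\]
By the Poincar\'e inequality, $\int_\Omega\min\{|\vartheta-c|,t\}^2\le C_\eta t\delta$. Hence $|\{|\vartheta-c|\ge t\}|\le C_\eta\delta/t$ for all $t\ge\delta$, and so $\|\vartheta-c\|_{L^{1/2}(\Omega)}\le C_\eta\delta$.

The minimal surface equation for the sheet reads
\[
\dv\bigg(\frac{r^2\nabla\vartheta}{\sqrt{1+r^2|\nabla\vartheta|^2}}\bigg)=O(\Lambda).
\]
We regard it as a linear equation for $\vartheta-c$. The local maximum principle \cite[Theorem 9.20]{GT}, which holds for every positive exponent, and interior gradient estimates give the result.
\end{proof}

Near the wire we have no graphical description. There we use the following substitute.

\begin{lem}\label{lem.noncon}
If $\delta\le\delta_\eta$, then
\[
\int_{M\cap B_{3/4}}(x\cdot\nu)^2\le C\eta^2\EE(1)+C_\eta\delta^2,
\]
with $C$ independent of $\eta$.
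\end{lem}

\begin{proof}
Let $v=x\cdot\nu$. Differentiating along $M$ gives $|\nabla v|\le C(b+r|A|)$. Also $|v|\le|X^\perp|+b$ in $B_1$. Summing Lemma~\ref{lem.int} over a Whitney covering of $B_{7/8}\setminus L$, we get $\int_{M\cap B_{7/8}}r^2|A|^2\le C\EE(1)+C\Lambda^2$. Therefore
\[
\int_{M\cap B_{7/8}}\big(v^2+|\nabla v|^2\big)\le C\EE(1)+C\delta^2 .
\]
On $B_{7/8}\cap\{r\ge\eta\}$ we have $|v|\le ra\le C_\eta\delta$, by Lemma~\ref{lem.sheets}.

Let $\chi$ be a cut-off equal to $1$ on $B_{3/4}\cap\{r\le\eta\}$ and supported in $B_{7/8}\cap\{r\le2\eta\}$. We can arrange that $|\nabla\chi|\le C$ on $\{r\le\eta\}$ and $|\nabla\chi|\le C/\eta$ elsewhere. Lemma~\ref{lem.hardy}, applied to $\chi v$, gives
\[
\int_M\chi^2v^2\le C\eta^2\int_{M\cap B_{7/8}}\big(v^2+|\nabla v|^2\big)+C\int_{M\cap B_{7/8}\cap\{r\ge\eta\}}v^2 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop.decay}
There are $\eps_1>0$, $\alpha\in(0,1)$ and $C$, depending only on $n$ and $Q$, such that if $m(2)\le\eps_1$, then
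\[
\delta(\rho)^2+\EE(\rho)\le C\rho^{2\alpha}\qquad\text{for all }\rho\le1 .
\]
\end{prop}

\begin{proof}
We will fix $\eta$ below, and then $\eps_1$. By \eqref{eq.delta}, Lemmas~\ref{lem.sheets} and~\ref{lem.noncon} apply at all scales, with $q=2\Theta(0)$.

\smallskip
\noindent\textbf{Step 1: An estimate for the mass.} Let $F(r,y)=c_n4^n\phi_{1/4}$, so that $\int_MF=\Theta(1/4)$. Take $0\le\chi\in C_c^\infty((1/4,1/2))$ with $\int\chi=1$, and put
\[
F_1(r,y)=\chi(r)\int_0^\infty F(s,y)\,ds,\qquad \xi(r,y)=\frac1r\int_0^r(F-F_1)(s,y)\,ds .
\]
Then $\xi\ge0$ is supported in $B_{3/4}$, $\xi\ge c>0$ in $B_{1/8}$, and $|\partial_r\xi|\le Cr$. Since $\dv_Mx=1+b^2$,
\[
\dv_M(\xi x)=F-F_1+\xi b^2-(\nabla\xi\cdot\nu)(x\cdot\nu),\qquad |\nabla\xi\cdot\nu|\le C\big(|x\cdot\nu|+b\big).
\]
The function $F_1$ has integral $1/2$ on a page. It is supported where $M$ consists of $q$ sheets, whose area element is $\sqrt{1+r^2|\nabla\vartheta_j|^2}\,dr\,dy$. So $\int_MF_1\le\Theta(0)+C_\eta\delta^2$. From \eqref{eq.fv}, Young's inequality and Lemma~\ref{lem.noncon} we obtain
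\begin{align*}
m(1/4)+c\,\EE(1/8)&\le C_\eta\delta^2+\frac C\eta\int_{M\cap B_{3/4}}(x\cdot\nu)^2+C\eta\,\EE(1)\\
&\le C_\eta\delta^2+C\eta\,\EE(1).
\end{align*}

\noindent\textbf{Step 2: Iteration.} Rescale Step 1 and use \eqref{eq.delta}. For $\rho\le1$,
\[
m(\rho/8)+c\,\EE(\rho/8)\le C_\eta\big(m(2\rho)-m(\rho/8)\big)+C\eta\,\EE(2\rho).
\]
Fix $\eta$ with $C\eta\le c/2$. Then $\mathcal F:=(1+C_\eta)m+c\,\EE$ satisfies $\mathcal F(\rho/8)\le\lambda\mathcal F(2\rho)$ for some $\lambda<1$. So $m$ and $\EE$ decay like a power, and by \eqref{eq.delta} so does $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.simple}]
\textbf{Step 1: Uniqueness.} After a dilation, Proposition~\ref{prop.decay} applies. By Lemma~\ref{lem.sheets} at all scales, near the origin $M\cap\{r\ge|X|/8\}$ consists of $q$ sheets with $|\nabla\vartheta_j|\le C|X|^{\alpha-1}$. Hence there are constants $\theta_j$ with
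\begin{equation}\label{eq.rate}
|\vartheta_j-\theta_j|+|X||\nabla\vartheta_j|\le C|X|^\alpha .
\end{equation}
So the tangent cone is unique, and it is the sum of the pages with angles $\theta_j$.

Suppose now that two sheets have the same limit page. Rotate so that this page is $\{x_2=0,\ x_1>0\}$. On it we use the coordinates $(s,y)=(x_1,y)$, and we write $\rho=|(s,y)|$.

\smallskip
\noindent\textbf{Step 2: The two sheets extend to a $C^{1,\mu}$ domain.} Let $\mu=\alpha/(8n)$ and $\gamma=\alpha/3$. If $X\in\overline M$ is close to $0$ and $r\ge|X|^{1+\mu}$, then $r^{-n}\int_{M\cap B_{r/2}(X)}b^2\le C|X|^{2\alpha-n\mu}$. By Lemma~\ref{lem.int}, $X$ is a regular point and
\[
b+r|A|\le C|X|^{\alpha/2}\quad\text{at }X .
\]
Follow either sheet along a slice, from $r=|y|$ towards $L$. The slice has curvature at most $C|y|^{\alpha/2}/r$. So it turns by at most $C|y|^{\alpha/2}\log(1/|y|)$ while $r\ge|X|^{1+\mu}$. Together with \eqref{eq.rate}, this shows that the two sheets extend as graphs $x_2=w_i(s,y)$ over
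\[
\mathcal U=\{s\ge2\rho^{1+\mu},\ 0<\rho\le\rho_0\},\qquad\text{with}\qquad \rho^{-1}|w_i|+|\nabla w_i|+s|D^2w_i|\le C\rho^\gamma .
\]

\noindent\textbf{Step 3: Hopf's argument.} Since $M$ is embedded, we may assume that $d:=w_2-w_1>0$ in $\mathcal U$. Subtracting the two equations, we find that $d$ is a supersolution of an operator
\[
\mathcal L_0=a_{ij}\partial_{ij}+\beta_i\partial_i-c_0,\qquad |a_{ij}-\delta_{ij}|\le C\rho^\gamma,\quad c_0\ge0,\quad |\beta_i|+c_0\le C\rho^\gamma/s .
\]
Let $h=s+s^{1+\mu/2}-6\rho^{1+\mu}$. For $\rho_0$ small, $a_{ij}\partial_{ij}h\ge c\,s^{\mu/2-1}$ in $\mathcal U$. The lower order terms of $\mathcal L_0h$ are bounded by $Cs^{\gamma/(1+\mu)-1}$, and $\gamma/(1+\mu)>\mu/2$. So $\mathcal L_0h>0$ for $\rho_0$ small.

Moreover, $h\le0$ on $\{s=2\rho^{1+\mu}\}$, and $d\ge\eps h$ on $\mathcal U\cap\{\rho=\rho_0\}$ for some $\eps>0$. By the maximum principle, $d\ge\eps h$ in $\mathcal U$. Thus $d(s,0)\ge\eps s/2$ for small $s$, which contradicts $|w_i|\le C\rho^{1+\gamma}$.
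\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.plateau}]
Take a closed curve in $M$ near $p$, and push it slightly in the direction $\nu$. The new curve is disjoint from $\overline M$. Its intersection number with $M$, which is zero, equals its linking number with $\partial M=\Gamma$. So $M$ is unlinked near $p$, and Theorem~\ref{thm.simple} applies.

The tangent current consists of $q_+$ pages with boundary $L$ and $q_-$ pages with boundary $-L$. They are all distinct, and $q_+-q_-=1$. If they lie in a hyperplane, then $q_++q_-\le2$, so $q_-=0$. If the current is minimizing, then any two pages of opposite signs must form a hyperplane, since otherwise one could cut the corner between them. So $q_-\ge1$ would force $q_+\le1$, and again $q_-=0$. In both cases the density is $1/2$, and Allard's theorem applies.
\end{proof}

\section{Entire solutions}\label{sec.entire}

In this section $g$ is the Euclidean metric. Given $\tau>0$, let $\mathcal S$ be the class of stable minimal hypersurfaces $M$ in $\R^{n+1}\setminus L$ such that
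\[
M\subset\{0\le\theta\le2\pi-\tau\},\qquad |M\cap B_\rho(z)|\le Q\rho^n\quad\text{for all }z\in L,\ \rho>0 .
\]
Constants may now depend on $\tau$. The class $\mathcal S$ is closed under dilations, translations along $L$, passing to components, and taking limits (forgetting multiplicities). Limits are two-sided because they lie in the simply connected domain $U=\{-\tau/2<\theta<2\pi-\tau/2\}$. By monotonicity and Lemma~\ref{lem.books}, every blow-down of a nonempty $M\in\mathcal S$ is a nonzero book, with smooth convergence away from $L$.

The goal of the section is the following Liouville theorem.

\begin{prop}\label{prop.liouville}
There is $\kappa_0>0$ such that the following holds for $0<\kappa\le\kappa_0$. If $M\in\mathcal S$ and $b\le\kappa$ on $M\cap\{r<1/4\}$, then $\sing M=\emptyset$ and $b<\kappa$ on all of $M$.
\end{prop}

The obstacle enters through the next lemma. For $\tau=0$ it is false, by Remark~\ref{rem.main}(3).

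\begin{lem}\label{lem.monotone}
There is no nonempty connected $\Sigma\in\mathcal S$ on which $\nu_y=f\,e$, with $f>0$ and $e\in L$ a constant unit vector.
\end{lem}

\begin{proof}
Such a $\Sigma$ is invariant in the directions of $L$ orthogonal to $e$. So is its singular set, which is therefore empty. We may thus assume that $n=2$.

Since $\Sigma$ is connected and closed in $U$, it separates $U$ into two components. Hence, along any transversal curve in $U$, successive crossings of $\Sigma$ have opposite signs. As $f>0$, each line parallel to $L$ meets $\Sigma$ at most once. So $\Sigma$ is a minimal graph $y=u(x)$ over a connected open set $D\subset\R^2\setminus\{0\}$.

\smallskip
\noindent\textbf{Step 1: If $x^0,x^1\in D$ and $|\theta(x^0)-\theta(x^1)|<\pi$, then $[x^0,x^1]\subset D$.} Otherwise the segment contains a point $x^*\in\partial D$, and $x^*\ne0$. Take $x^{(i)}\to x^*$ in $D$. Since $\Sigma$ is closed in $\R^3\setminus L$, we have $|u(x^{(i)})|\to\infty$. A subsequence of the translates $\Sigma-u(x^{(i)})e$ converges to a surface through $(x^*,0)$.

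Since $\int_{\Sigma\cap\{r<R\}}f\le\pi R^2$ for all $R$, this limit has $f=0$. So it contains $l\times\R$, where $l\ni x^*$ is a straight line or a ray from the origin. As $u$ is locally bounded in $D$, the set $l$ is disjoint from $D$. But $l$ separates $x^0$ from $x^1$ in the slit plane, and $D$ is connected. This is a contradiction.

\smallskip
\noindent\textbf{Step 2: A blow-down has at most two pages.} Let $\theta_1\le\dots\le\theta_q$ be the angles of the pages of a blow-down along $R=R_i\to\infty$, repeated according to multiplicity. Suppose that $\theta_{j+1}-\theta_j<\pi$ for some $j$.

Fix $\eta>0$ small. In the slice $\{y=0\}$, consider the portions $\{\eta R\le r\le R\}$ of the two corresponding sheets. They are level curves of $u$. Together with the two chords that join their endpoints, they form a closed curve. By Step 1, this curve lies in $D$ and can be contracted in $D$ along chords. So the divergence-free field $\nabla u/\sqrt{1+|\nabla u|^2}$ has zero flux through it.

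On the level curves this field is normal and has length $\sqrt{1-f^2}\to1$. The two sheets are consecutive, so $\nu\cdot J$ has opposite signs on them, and their fluxes add up. On the chords the field has length at most $1$. Dividing by $R$ and letting $R\to\infty$,
\[
2(1-\eta)\le2(1+\eta)\sin\frac{\theta_{j+1}-\theta_j}2 ,
\]
which is false for $\eta$ small. Hence all gaps are at least $\pi$. Since $\theta_q-\theta_1<2\pi$, we get $q\le2$.

\smallskip
\noindent\textbf{Step 3: Conclusion.} If $\overline\Sigma\cap L=\emptyset$, then $\Sigma$ is a complete minimal surface with density at most $1$ at infinity. So it is a plane, necessarily parallel to $L$, and $f=0$.

Otherwise let $z\in\overline\Sigma\cap L$, with density $q'/2$. Then $1\le q'\le q\le2$. Both $q'$ and $q$ are congruent modulo $2$ to the intersection number of $\Sigma$ with a circle around $L$, so $q'=q$. By monotonicity, $\Sigma$ is a cone with vertex $z$. Hence it is a book, and again $f=0$.
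\end{proof}

Next we build the test function. The components of $\nu_y$ are Jacobi fields. So, where $b>0$,
\[
\Delta b+|A|^2b=\frac{\mathcal K}b,\qquad \mathcal K:=|\nabla\nu_y|^2-|\nabla b|^2=b^2\big|\nabla(\nu_y/b)\big|^2 .
\]
We have $|\nabla\nu_y|^2=\tr(A^2S)$, where $S$ is the projection onto $L$, compressed to the tangent space. The eigenvalues of $S$ are $0$, $1-b^2$, and $1$ with multiplicity $n-2$. Since $A$ is traceless, each of its eigenvalues has square at most $\frac{n-1}n|A|^2$. Hence
\begin{equation}\label{eq.kato}
|\nabla\nu_y|^2\ge\frac{1-b^2}n|A|^2 .
\end{equation}
Let $b_0=(2n)^{-1/2}\le1/2$. From $\Delta b^2=2|\nabla\nu_y|^2-2b^2|A|^2$ and \eqref{eq.kato},
\begin{equation}\label{eq.sub}
\Delta b^2\ge-2|A|^2\,\mathbf 1_{\{b>b_0\}} .
\end{equation}

For $0<\kappa\le1/(8n)$ define
\[
G=(b-\kappa)_++2n\kappa\,(b-\kappa)_+^2 .
\]
On $\{b>\kappa\}$, a direct computation gives
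\begin{align*}
\Delta G+|A|^2G&\ge\frac{\mathcal K}b+4n\kappa|\nabla b|^2-\kappa(1+2nb^2)|A|^2\\
&\ge\frac{\mathcal K}{2b}+4n\kappa|\nabla\nu_y|^2-\kappa(1+2nb^2)|A|^2 .
\end{align*}
If $b\le b_0$, the last two terms add up to at least $(3-2)\kappa|A|^2$, by \eqref{eq.kato}. Thus
\begin{equation}\label{eq.G}
\Delta G+|A|^2G\ge\frac{\mathcal K}{2b}-C\kappa|A|^2\,\mathbf 1_{\{b>b_0\}}\qquad\text{on }\{b>\kappa\}.
\end{equation}

By stability, $M$ carries a positive Jacobi field $h$; see \cite{FCS}. We fix any such $h$ and set
\[
\mathcal D:=h^2\big|\nabla(G/h)\big|^2+G\,\mathcal K/b\ \ge0 .
\]

\begin{lem}\label{lem.gain}
There are $N$, $c>0$ and $\kappa_0>0$ such that the following holds for $M\in\mathcal S$ and $\kappa\le\kappa_0$. If $P\in M$, $b(P)>b_0$ and $\ell=r(P)$, then
\[
\int_{M\cap B_{\ell/2}(P)}G^2\ge c\,\ell^n,\qquad\qquad \int_{M\cap B_{N\ell}(P)\cap\{r>\ell/N\}}\mathcal D\ge c\,\ell^{n-2}.
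\]
\end{lem}

\begin{proof}
Scale so that $\ell=1$, and translate so that $y(P)=0$. By Lemma~\ref{lem.int}, $\int_{M\cap B_{1/2}(P)}b^2\ge c$. This gives the first inequality for $\kappa_0$ small.

If the second one fails, there are $M_i$, $h_i$, $P_i$, with $\kappa_i\to0$ and $N_i\to\infty$, for which the integrals tend to $0$. A subsequence of $M_i$ converges, and the limit has a component $\Sigma\in\mathcal S$ on which $b\not\equiv0$. Over compact subsets of $\Sigma$, the $M_i$ consist of ordered normal graphs that converge smoothly. We keep the lowest one.

The density $\mathcal D$ does not change when $h_i$ is multiplied by a constant. So we may normalize $h_i$ at one point of this graph. By the Harnack inequality, a subsequence of $h_i$ converges to a positive Jacobi field $h$ on $\Sigma$. Also $G_i\to b$ locally uniformly, with local Lipschitz bounds. By lower semicontinuity, $b/h$ is constant on $\Sigma$. So $b>0$ everywhere, and then also $\mathcal K=0$. This means that $\nu_y/b$ is constant, contradicting Lemma~\ref{lem.monotone}.
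\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.liouville}]
Let $\varphi$ be a cut-off equal to $1$ in $B_R$, supported in $B_{3R/2}$, with $|\nabla\varphi|\le C/R$. By assumption, $G$ vanishes near $L$. In particular
\[
\mathcal I:=\int_{M\cap\{b>b_0\}}|A|^2\varphi^2<\infty .
\]

\noindent\textbf{Step 1: The curvature of the necks.} We compute the second variation of $G\varphi$ in two ways:
\[
\int_Mh^2\big|\nabla(G\varphi/h)\big|^2=\int_MG^2|\nabla\varphi|^2-\int_M\varphi^2G\,(\Delta G+|A|^2G).
\]
Near $\sing M$ we insert a cut-off and use Fatou's lemma, so we keep only the inequality ``$\le$''. By \eqref{eq.G},
\begin{equation}\label{eq.D}
\int_M\varphi^2\mathcal D\le\frac C{R^2}\int_{M\cap B_{3R}}G^2+C\kappa\,\mathcal I .
\end{equation}

By Vitali's lemma, we can cover $M\cap\{b>b_0\}\cap B_{3R/2}$ by balls $W_j=B_{\ell_j/4}(P_j)$ centered in this set, with $\ell_j=r(P_j)$, such that the balls $B_{\ell_j/20}(P_j)$ are disjoint. The balls $B_{\ell_j/2}(P_j)\subset B_{3R}$ have bounded overlap. So do the sets $W_j^*=B_{N\ell_j}(P_j)\cap\{r>\ell_j/N\}$. By Lemmas~\ref{lem.int} and~\ref{lem.gain},
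\begin{align*}
\mathcal I\le C\sum_j\ell_j^{n-2}\sup_{W_j}\varphi^2&\le C\sum_j\Big(\ell_j^{n-2}\inf_{W_j^*}\varphi^2+\frac{\ell_j^n}{R^2}\Big)\\
&\le C\int_M\varphi^2\mathcal D+\frac C{R^2}\int_{M\cap B_{3R}}G^2 .
\end{align*}
The constants here and in \eqref{eq.D} do not depend on $\kappa$. For $\kappa_0$ small we can therefore absorb, and we obtain
\begin{equation}\label{eq.necks}
\mathcal I\le\frac C{R^2}\int_{M\cap B_{3R}}G^2 .
\end{equation}

\noindent\textbf{Step 2: $b\le\kappa$ everywhere.} Let $v=(b^2-\kappa^2)_+$, so that $G\le v/\kappa$. By \eqref{eq.sub} and \eqref{eq.necks},
\[
\int_M|\nabla(v\varphi)|^2\le\int_Mv^2|\nabla\varphi|^2+2\,\mathcal I\le\frac{C_\kappa}{R^2}\int_{M\cap B_{3R}}v^2 .
\]
All blow-downs of $M$ are books. Hence, given $\eta>0$, we have $v=0$ on $M\cap B_{3R}\cap\{r\ge\eta R\}$ for all large $R$. Lemma~\ref{lem.hardy}, rescaled, gives
\[
\int_{M\cap B_R}v^2\le C_\kappa\,\eta^2\int_{M\cap B_{3R}}v^2 .
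\]
Choose $\eta$ with $C_\kappa\eta^2\le3^{-n-1}$ and iterate. Since $\int_{M\cap B_R}v^2\le QR^n$, we get $v\equiv0$.

\smallskip
\noindent\textbf{Step 3: Strict inequality.} For $\kappa_0$ small, Lemma~\ref{lem.int} now shows that $\sing M=\emptyset$, and $b^2$ is subharmonic by \eqref{eq.sub}. If $b=\kappa$ at some point, then $b\equiv\kappa$ on a component of $M$. This is impossible, because the blow-downs of that component are nonzero books.
\end{proof}

\section{Barriers and dichotomy}\label{sec.barrier}

We return to a general metric $g$. In this section $M$ is a stable minimal hypersurface in $B_4\setminus L$, and $\theta$ has a continuous branch on $\overline M\setminus L$ with oscillation at most $7$.

\begin{lem}\label{lem.barrier}
There is $K=K(n)$ with the following property. Let $|y_1|\le1$, $\ell>0$, $0<\eta\le1/4$, and set
\[
\lambda(y)=3\big(\ell+|y-y_1|^2\big),\qquad \mathcal R=\{\lambda(y)\le r\le\eta\}.
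\]
Let $M'$ be relatively open and closed in $\overline M\cap\mathcal R$. Assume that $\theta\le t+7$ on $M'$ and that $\theta\le t$ on $M'\cap\{r=\eta\}$. Then
\[
\theta\le t+K\eta+7\lambda/r\qquad\text{on }M' .
\]
The same holds with $-\theta$ in place of $\theta$.
\end{lem}

\begin{proof}
Let $w=\theta-7\lambda/r+Kr$. We have $w\le t+K\eta$ on $M'\cap\partial\mathcal R$. So it suffices to exclude a maximum of $w|_{M'}$ in the interior of $\mathcal R$. At such a point $\overline M$ lies on one side of a smooth hypersurface. Its tangent cones then lie in a half-space, so they are multiples of a hyperplane, and the point is regular.

Consider the operator $\mathcal L=r^{-2}\dv_M(r^2\nabla\,\cdot\,)$. Recall that $\Delta_Mx=O(\Lambda)$, and hence $\Delta_Mr=r|\nabla\theta|^2+O(\Lambda)$. In $\mathcal R$ we find
\begin{gather*}
\mathcal L\theta=\frac{x_1\Delta_Mx_2-x_2\Delta_Mx_1}{r^2}\ge-\frac Cr,\qquad
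\mathcal Lr\ge\frac{|\nabla x|^2}r-C\Lambda\ge\frac1{2r},\\
\mathcal L\Big(\frac\lambda r\Big)=\frac{r\Delta_M\lambda-\lambda\Delta_Mr}{r^2}\le\frac Cr .
\end{gather*}
So $\mathcal Lw>0$ for $K$ large, and there is no interior maximum.
\end{proof}

Suppose now that $b+\Lambda\le\eps$ on $M$, with $\eps$ small. By Lemma~\ref{lem.int}, $M$ has no singular points in $B_2$, and $r|A|\le C\eps$ there. The slices are then smooth curves with curvature at most $C\eps/r$. Along them $(r^2)''\ge1$ with respect to arclength. So, for $|y|\le1$, each component of a slice in $\{r<1\}$ is of one of two types:
\begin{itemize}
\item a \emph{spoke}, along which $r$ decreases from $1$ to $0$;
\item an \emph{arch}, with both ends on $\{r=1\}$. On it $r$ has a single critical point, a positive minimum, which we call the \emph{height} of the arch.
\end{itemize}

Order the ends of these curves according to $\theta$. An arch separates from $L$ every curve that has an end between its own two ends. Such a curve is then a higher arch. Hence \emph{the highest arch of a slice joins two consecutive ends}.

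The next lemma says that either there is a gap of exactly $\pi$, or all sheets are attached to the wire.

\begin{lem}\label{lem.arches}
Let $M_i$ be as above, with $\sup_{M_i}b+\Lambda_i\to0$. Assume that the $M_i$ converge to a book, and that the angles of their $q$ sheets tend to $\theta_1\le\dots\le\theta_q$. If $\theta_{j+1}-\theta_j\ne\pi$ for all $j$, then for $i$ large no slice of $M_i$ with $|y|\le1/2$ contains an arch.
\end{lem}

\begin{proof}
For $|y|\le1$, let $\ell(y)$ be the height of the highest arch in the slice $y$ of $M_i$, or $0$ if there is none. This function is continuous, and it tends to $0$ uniformly as $i\to\infty$.

Suppose that, along a subsequence, $\ell(y_0)>0$ for some $|y_0|\le1/2$ depending on $i$. Let $y_1$ maximize $\sqrt{\ell(y)}-|y-y_0|$, and let $\ell_1=\ell(y_1)>0$. Then $|y_1-y_0|\to0$ and
\[
\ell(y)\le\big(\sqrt{\ell_1}+|y-y_1|\big)^2<3\big(\ell_1+|y-y_1|^2\big).
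\]
Fix $\eta>0$ small, and let $\mathcal R$ be as in Lemma~\ref{lem.barrier}, with $\ell=\ell_1$. The function $r$ has no critical points on the slices inside $\mathcal R$. Therefore $M_i\cap\mathcal R$ consists of $q$ disjoint sheets, each of them open and closed. Applying Lemma~\ref{lem.barrier} to each sheet, for $\theta$ and for $-\theta$, we get
\[
|\vartheta_j(r,y_1)-\theta_j|\le o(1)+K\eta+21\,\ell_1/r\qquad\text{for }3\ell_1\le r\le\eta .
\]

The highest arch of the slice $y_1$ joins two consecutive sheets. Passing to a subsequence, they are the sheets $j$ and $j+1$ for all $i$. Rescaled by $1/\ell_1$, this arch converges to a straight line at distance $1$ from the origin. So, for each fixed $R\ge3$,
\[
\vartheta_{j+1}(R\ell_1,y_1)-\vartheta_j(R\ell_1,y_1)\to\pi-2\arcsin(1/R).
\]
Letting $i\to\infty$, then $R\to\infty$ and $\eta\to0$, we find $\theta_{j+1}-\theta_j=\pi$, a contradiction.
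\end{proof}

\section{Regularity of solutions}\label{sec.reg}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Choose the Fermi coordinates so that the inner conormal of $\OO$ is $\partial_{x_1}$ along $\Gamma$. Near $p=0$, the angle $\theta$ has a continuous branch on the complement of $\OO$, with values in $[-Cr,2\pi+Cr]$. By Theorem~\ref{thm.simple}, the angles of the sheets of $M$ tend to limits $\theta_1<\dots<\theta_q$ in $[0,2\pi]$, which are distinct modulo $2\pi$. In particular $\theta_q-\theta_1<2\pi$.

\smallskip
\noindent\textbf{Step 1: $M$ omits a sector.} Fix $\eta>0$. After a large dilation, $\theta\le\theta_q+\eta$ on $M\cap B_2\cap\{r\ge\eta\}$. Apply Lemma~\ref{lem.barrier} with $M'=\overline M\cap\mathcal R$, for each $|y_1|\le1$, and let $\ell\to0$. This gives $\theta\le\theta_q+(K+1)\eta$ on $M\cap B_1$. The lower bound is similar. So, after a further dilation, the oscillation of $\theta$ on $M$ is at most $2\pi-\tau$ for some $\tau>0$.

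\smallskip
\noindent\textbf{Step 2: $b(X)\to0$ as $X\to0$.} In this step we measure $b$ with the metric $g$, so that it is not affected by changes of origin. Fix $\kappa\in(0,\kappa_0]$, where $\kappa_0$ is given by Proposition~\ref{prop.liouville} for $\tau$ and for a bound on the area ratios of $M$. Call a point of $M$ \emph{bad} if $b>\kappa$ there. Let $Z$ be the set of points of $L\cap B_1$ that are limits of bad points. We claim that $Z=\emptyset$.

Suppose not. Densities are half-integers, so $Z$ has a point of least density, which we take as the origin. By upper semicontinuity, all points of $Z$ near $0$ have this same density.

Let $X_i\to0$ be bad points, and let $z_i\in Z$ be such that $d_i:=|X_i-z_i|=\dist(X_i,Z)$. Since $z_i\to0$ and the density at $z_i$ equals the density at $0$, the function $m$ centered at $z_i$ tends to zero at every fixed multiple of the scale $d_i$. By Lemma~\ref{lem.books}, a subsequence of $(M-z_i)/d_i$ converges to a book, smoothly away from $L$. As $X_i$ is bad, it follows that $r(X_i)/d_i\to0$.

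The closed ball $\mathcal B_i=\overline B_{d_i/2}(X_i)$ is disjoint from $Z$. So the bad points of $\mathcal B_i$ stay at a positive distance from $L$, and
\[
T_i:=\sup\Big\{\frac{\dist(X,\partial\mathcal B_i)}{r(X)}\ :\ X\in\mathcal B_i\text{ bad}\Big\}
\]
is finite. Moreover $T_i\to\infty$. Choose a bad point $P_i$ at which the quotient is at least $T_i/2$, and let $\ell_i=r(P_i)$. Every bad point of $B_{T_i\ell_i/4}(P_i)$ then has $r\ge\ell_i/4$.

Rescale by $1/\ell_i$ around the projection of $P_i$ on $L$. Up to a subsequence and a rotation, we obtain a limit $M_\infty\in\mathcal S$ with $b\le\kappa$ on $\{r<1/4\}$. By Proposition~\ref{prop.liouville}, $M_\infty$ is smooth and has $b<\kappa$. So the convergence is smooth near the limit of the points $P_i$, where $b\ge\kappa$. This contradiction proves the claim.

We return to the origin $p$. Since $\kappa$ is arbitrary, $b(X)\to0$ as $X\to0$. After a dilation we are in the setting of Lemma~\ref{lem.arches}. In particular there are no singular points near $0$, and the slices consist of spokes and arches with $q$ ends in all.

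\smallskip
\noindent\textbf{Step 3: Splitting.} Assume first that no gap $\theta_{j+1}-\theta_j$ equals $\pi$. By Lemma~\ref{lem.arches}, applied to the blow-ups at $0$, there are no arches near $0$. So $M$ is locally a disjoint union of $q$ sheets. Each of them is stationary away from $\Gamma$ and has density $1/2$ at $0$. By Allard's theorem they are pieces of type (a).

Assume now that $\theta_{j_0+1}-\theta_{j_0}=\pi$. There is only one such index $j_0$. We claim that, in every slice close to $y=0$ that contains an arch, the highest arch joins the ends $j_0$ and $j_0+1$.

Otherwise there are slices $y_i\to0$ whose highest arch joins the ends $j$ and $j+1$, with $j\ne j_0$. Its height $\ell_i$ tends to $0$. For $s>\ell_i$, the slice $y_i$ meets $\{r=s\}$ in $q$ points. Let $\gamma_1(s),\dots,\gamma_{q-1}(s)$ be the gaps between their angles. These are continuous functions of $s$, with sum at most $2\pi-\tau$.

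Rescaled by $1/\ell_i$, the arch converges to a line. So $\gamma_j(R_i\ell_i)\to\pi$ if $R_i\to\infty$ slowly enough, and hence $\gamma_{j_0}(R_i\ell_i)\le\pi-\tau+o(1)$. On the other hand, by \eqref{eq.rate} we have $\gamma_{j_0}(s_i)\to\pi$ for $s_i=|y_i|+R_i\ell_i$, and we may assume that $s_i\to0$. So there is $s_i'\in[R_i\ell_i,s_i]$ with $\gamma_{j_0}(s_i')=\pi-\tau/2$. At this scale \emph{all} gaps are at most $\pi-\tau/2$.

Rescale by $1/s_i'$ around $(0,y_i)$. By Step 2, a subsequence converges, smoothly away from $L$, to a union of pages and of hyperplanes parallel to $L$ and disjoint from it. There are no such hyperplanes, since the slice $y_i$ has no arch higher than $\ell_i=o(s_i')$. So the limit is a book with no gap equal to $\pi$. By Lemma~\ref{lem.arches} the slice $y_i$ has no arch, a contradiction. This proves the claim.

Consequently, in each slice near $0$, the ends $j_0$ and $j_0+1$ either belong to two spokes or are joined to each other. The union $M'$ of these curves is thus open and closed in $M$ near $0$. The tangent book of $M\setminus M'$ has no gap equal to $\pi$: the old gaps are less than $\pi$, and the new one, if there is one, is greater than $\pi$. By the first case, $M\setminus M'$ consists of pieces of type (a).

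\smallskip
\noindent\textbf{Step 4: The piece $M'$.} Rotate so that $\theta_{j_0}=0$. Let $\mathcal C=\overline{M'}\cap L$. The surface $M'$ has density $1$ at $0$, and it meets circles around $L$ an even number of times modulo $2$. So its density is at least $1$ at every point of $\mathcal C$, and it is exactly $1$ at the points of $\mathcal C$ near $0$. After a dilation, Proposition~\ref{prop.decay} applies to $M'$ at all these points $z$, with $Q$ depending only on $n$. Hence
\[
\int_{M'\cap B_\rho(z)}b^2\le C\rho^{n+2\alpha},\qquad \alpha=\alpha(n).
\]

Let $X\in M'$ be close to $0$, and let $d=\dist(X,\mathcal C)\ge r$. Then $M'$ is a stable minimal hypersurface in the whole ball $B_d(X)$. Lemma~\ref{lem.int} gives
\[
|A|(X)\le Cd^{\alpha-1}\le Cr^{\alpha-1}.
\]
Since $(r^2)''\ge1$ along the slices, the total curvature of a slice of $M'$ inside $\{r\le s\}$ is at most $Cs^\alpha$. By \eqref{eq.rate}, the slices with $|y|\le s$ are almost parallel to the $x_1$-axis at $r=s$. As $b$ is small, $\overline{M'}$ is near $0$ a graph $x_2=u(x_1,y)$ with small gradient, and
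\[
|D^2u|\le C|x_1|^{\alpha-1}\qquad\text{for }x_1\ne0 .
\]
Thus $u$ is $C^{1,\alpha}$ up to $\{x_1=0\}$ from each side. It is smooth outside $\mathcal C$, and $\nabla u(0)=0$. Finally, along each arch $\theta$ runs continuously from about $0$ to about $\pi$. So the arches pass through $\{x_1=0,\ x_2>0\}$, and $u\ge0$ on $\{x_1=0\}$. This is the piece of type (b).
\end{proof}

\section{Monotonicity formula and blow-ups}\label{sec.mono}

In this section $V$ is any varifold as in Theorem~\ref{thm.unique}, and $k\ge1$. Let $\Psi$ be a $C^2$ function of $\omega\in S^k$. In case (i), we also allow $\Psi$ to be a $C^2$ function of the bounded branch of $\theta$. We regard its spherical Hessian $\nabla^2\Psi$ as a quadratic form on the normal space of the page, and we define
\[
I_\Psi(\rho):=\rho^{-n-2}\int\zeta_\rho\,r^2\,\Psi\,d\|V\| .
\]

\begin{prop}[Monotonicity formula]\label{prop.mono}
For $\rho\le1$,
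\[
\Big|\rho\,I_\Psi'(\rho)-\rho^{-n}\int\phi_\rho\tr(P_T\nabla^2\Psi)\,dV\Big|\le C_\Psi\Big(\rho^{-n-1}\int\zeta_\rho\,a\,|X^\perp|\,dV+\delta(\rho)^2\Big).
\]
In particular, if $\nabla^2\Psi\ge\Pi$ on $\spt\|V\|$, then
\begin{equation}\label{eq.mono}
\rho\,I_\Psi'(\rho)+C_\Psi\,\delta(\rho)^2\ge\frac12\,\rho^{-n}\int\phi_\rho\,a^2\,dV .
\end{equation}
\end{prop}

\begin{proof}
Let $Y=r\,\nabla_{S^k}\Psi(\omega)$. This field is Lipschitz, vanishes on $L$, and satisfies $Y\cdot X=0$. For $v$ normal to the page,
\[
\partial_rY=\nabla_{S^k}\Psi,\qquad \partial_vY=\nabla^2\Psi\,v-(\nabla_{S^k}\Psi\cdot v)\,\omega .
\]
So the symmetric part of $DY$ is $\nabla^2\Psi$. Since $\nabla\phi_\rho=-\rho^{-2}\zeta_\rho X$, testing \eqref{eq.fv} with $\phi_\rho Y$ gives
\begin{equation}\label{eq.first}
\int\phi_\rho\tr(P_T\nabla^2\Psi)\,dV=-\rho^{-2}\int\zeta_\rho\,Y\cdot X^\perp\,dV+O(\Lambda\rho^{n+1}).
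\end{equation}

Next let $w=r^2\Psi$. It is $2$-homogeneous, and $\nabla w=Y+2\Psi x$. We have
\[
\dv_T(\zeta_\rho wX)=(n+2)\zeta_\rho w+w\,X\cdot\nabla\zeta_\rho-\big(\zeta_\rho\nabla w+w\nabla\zeta_\rho\big)\cdot X^\perp .
\]
The integral of the first two terms on the right is $-\rho^{n+3}I_\Psi'(\rho)$. Hence, by \eqref{eq.fv},
\[
\rho\,I_\Psi'(\rho)=-\rho^{-n-2}\int\big(\zeta_\rho Y+2\zeta_\rho\Psi x+w\nabla\zeta_\rho\big)\cdot X^\perp\,dV+O(\Lambda\rho).
\]
The term with $Y$ is given by \eqref{eq.first}. For the other two, \eqref{eq.a} gives $|x\cdot X^\perp|\le\rho\,a|X^\perp|$, and $|w\nabla\zeta_\rho\cdot X^\perp|\le C_\Psi|X^\perp|^2$ because $\nabla\zeta_\rho$ is parallel to $X$. This proves the first inequality. The second follows from Young's inequality, since $\zeta^2\le64\,\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.unique}]
Take $\Psi=\theta^2/2$ in case (i), and $\Psi=-\omega\cdot e/c$ in case (ii). In both cases $\nabla^2\Psi\ge\Pi$ on the support of $V$. The function $I_\Psi$ is bounded, and $\int_0^1\delta(\rho)^2\,d\rho/\rho<\infty$ by \eqref{eq.delta}. Integrating \eqref{eq.mono}, we obtain
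\begin{equation}\label{eq.dini}
\int_{B_{1/2}}\frac{a^2}{|X|^n}\,dV<\infty .
\end{equation}
So every tangent varifold at the origin has $a=0$. By Remark~\ref{rem.book}, it has the form $\int|H_\omega|\,d\sigma(\omega)$.

Now let $\Psi\in C^2(S^k)$ be arbitrary. By Proposition~\ref{prop.mono} and \eqref{eq.a},
\[
|\rho\,I_\Psi'(\rho)|\le C_\Psi\Big(\rho^{-n}\int_{B_\rho}a^2\,dV+\Lambda\rho\Big).
\]
By \eqref{eq.dini}, $I_\Psi'$ is integrable near $0$, so $I_\Psi(\rho)$ has a limit as $\rho\to0$. For any tangent varifold, this limit equals a positive dimensional constant times $\int\Psi\,d\sigma$. Hence $\sigma$ is the same for all tangent varifolds.

If $V$ is integral, so is its tangent varifold, by Allard's compactness theorem. Then $\sigma$ is a finite sum of Dirac masses with integer weights.
\end{proof}

\end{document}
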